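\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[The remainder in Weyl's law for $\GL(n)$]{Failure of square-root cancellation in Weyl's law for the joint spectrum of $\GL(n)$}
\author{Claude}
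\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove lower bounds for the remainder in Weyl's law for the joint spectrum of $\GL_n(\Z)$ and of unit groups of division algebras of degree $n$ over $\Q$. For $n=2$ they have the square-root size found by Selberg. For every $n\ge3$ they exceed that size by a power. The number of spectral parameters in a ball of radius about $1$, with expected value $E$, has variance at least $E^{2-2/n-o(1)}$, so it is not Poissonian. For the dilates of a generic convex body, the remainder infinitely often exceeds $T^{d-(n+1)/2-\varepsilon}$, where the main term has order $T^d$. The cause is a correlation between the spectrum and an explicit oscillating function.

\medskip
\noindent\textsc{R\'esum\'e.} Nous minorons le reste dans la loi de Weyl pour le spectre joint de $\GL_n(\Z)$ et des groupes d'unit\'es d'alg\`ebres \`a division sur $\Q$. D\`es que $n\ge3$, les fluctuations d\'epassent d'une puissance celles d'un processus de Poisson.
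\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context}
Let $n\ge2$, $G=\{g\in\GL_n(\R):|\det g|=1\}$ and $K=\mathrm O(n)$. Put
\[
r=n-1,\qquad N=\tfrac12n(n-1),\qquad d=N+r.
\]
The symmetric space $G/K$ has rank $r$ and dimension $d$. Let $\Gamma\subset G$ be a lattice. A joint eigenfunction of the invariant differential operators on $\Gamma\backslash G/K$ has a spectral parameter $\lambda$. If the parameter is tempered and regular, it is a point of the chamber
\[
\fa^+=\{\tau\in\R^n:\ \tau_1>\dots>\tau_n,\ \textstyle\sum\tau_j=0\}.
\]
Weyl's law compares the number of parameters in a region with its Plancherel measure. For a fixed convex body $\Omega$, both have order $T^d$ on $T\Omega$. For compact manifolds, Duistermaat, Kolk and Varadarajan \cite{DKV} bound the difference by $O(T^{d-1})$. Lapid and M\"uller \cite{LM} and Matz and Templier \cite{MT} give power savings for congruence subgroups of $\GL_n(\Z)$. We are concerned with the opposite question: how large must the remainder be?

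For arithmetic surfaces there is a classical answer. Selberg proved that the remainder is $\Omega(T^{1/2}/\log T)$, see \cite[Chapter 2]{Hej}. The spectrum was later observed to fluctuate like a Poisson process \cite{BGGS,BSS,Sar}, and Luo and Sarnak \cite{LS} proved a lower bound for the number variance that has the Poisson size up to logarithms. In both theorems, the fluctuation is about the square root of the number of eigenvalues within distance $1$ of the boundary of the region.

In higher rank the same principle predicts a variance $T^{N+o(1)}$ for unit balls at distance $T$ from the origin, and a remainder $T^{(d-1)/2+o(1)}$ for bodies of size $T$. We do not know of a formal statement of this prediction in print, but it is the direct extension of the picture in rank one. Nor do we know of earlier lower bounds in higher rank, beyond those that come from a fixed conjugacy class in the trace formula. A fixed regular split class contributes only a bounded term to the spectral density. For a division algebra of prime degree, every noncentral class is regular.

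\subsection{Our results}\label{par:results}
We show that the prediction is false for every $n\ge3$. The lattice is of one of the following types.
\begin{itemize}
\item[(C)] $\Gamma$ is cocompact and $\tr\gamma\in\Z$ for all $\gamma\in\Gamma$. Examples are the finite index subgroups of the unit group of an order in a central division algebra of degree $n$ over $\Q$ that splits over $\R$.
\item[(Z)] $\Gamma=\GL_n(\Z)$.
\end{itemize}
Let $\Lambda^+$ be the multiset of parameters of the discrete spectrum of $L^2(\Gamma\backslash G/K)$ that lie in $\fa^+$. In case (Z) they all belong to cusp forms, since the residual spectrum is not tempered.

For $\tau\in\fa^+$ and an integer $m\ge1$, put
\[
\sigma_j(\tau)=\tau_j-\tau_n\quad(1\le j\le r),\qquad
\Phi_m(\tau)=\sum_{j=1}^r\sigma_j(\tau)\Bigl(\log\frac{\sigma_j(\tau)}{2\pi m}-1\Bigr).
\]
Our first result says that the spectrum correlates with $e^{i\Phi_m}$.

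\begin{theo}[cf. \ref{thm:corr}]\label{intro:corr}
Let $W\in C_c^\infty(\fa^+)$ be nonnegative and nonzero. There is an integer $M$ such that, for all large $T$,
\[
\max_{1\le m\le M}\ \Bigl|\sum_{\lambda\in\Lambda^+}W\Bigl(\frac{\lambda}{2\pi mT}\Bigr)e^{i\Phi_m(\lambda)}\Bigr|\asymp T^{d-r/2}.
\]
\end{theo}

\noindent
The sum has about $T^d$ terms, so square-root cancellation would give $T^{d/2}$. We have $d-r/2>d/2$.

We allow any smooth main term in Weyl's law, so that our bounds cannot be explained by smooth terms of lower order. Call a measure $\mu=\beta(\tau)\,d\tau$ on $\fa^+$ \emph{admissible} if, for each compact $\cK\subset\fa^+$, the functions $\tau\mapsto T^{-N}\beta(T\tau)$, $T\ge1$, and each of their derivatives are bounded on $\cK$ uniformly in $T$. The Plancherel measure is admissible: its density is a constant times $\prod_{i<j}(\tau_i-\tau_j)\tanh\frac\pi2(\tau_i-\tau_j)$. Fix an admissible $\mu$, and define the remainder as the measure
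\[
D(S)=\#(\Lambda^+\cap S)-\mu(S).
\]
Let $\cC$ be a nonempty open cone with $\overline\cC\smallsetminus\{0\}\subset\fa^+$. Put $\cC(a,b)=\{\tau\in\cC:a<|\tau|<b\}$, and let $B(\tau,\varrho)$ be the ball of centre $\tau$ and radius $\varrho$.

\begin{theo}[cf. \ref{thm:var}]\label{intro:var}
There are $c,\eta>0$ such that, for all large $T$ and all $0<\varrho\le\eta T$,
\[
\frac1{T^r}\int_1^2\int_{\cC(cT,T)}|D(B(\tau,s\varrho))|^2\,d\tau\,ds
\ \gg\ \frac{(\varrho^rT^N)^2}{T^{r}\,(1+\varrho\log T)^{n}}.
\]
\end{theo}

\noindent
For $\varrho=1$ the expected number of points is $E\asymp T^N$, and the bound is $E^{2-2/n}(\log E)^{-n}$. This is the Poisson size, up to logarithms, only for $n=2$. At the other end of the range we obtain:

\begin{cor}[cf. \ref{cor:ball}]
For every large $T$ there is a ball $B\subset\fa^+$, with centre in $\cC(cT,T)$ and radius $\asymp T$, such that
\[
|D(B)|\gg T^{d-r-1/2}(\log T)^{-n/2}.
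\]
\end{cor}

\noindent
For $n=2$ this is Selberg's bound. For $n\ge3$ the exponent exceeds $(d-1)/2$. Convex bodies give a still larger remainder, even for the dilates of a single body.

\begin{theo}[cf. \ref{thm:convex}]
Let $\omega$ be a positive function with $\omega(T)\to0$. For a residual set of convex bodies $\Omega\subset\fa^+$, there are arbitrarily large $T$ with
\[
|D(T\Omega)|>\omega(T)\,\frac{T^{d-1-r/2}}{\log T}.
\]
\end{theo}

\noindent
By Klee's theorem \cite{Klee}, one may take $\Omega$ strictly convex with $C^1$ boundary. For $n=3$ the main term has order $T^5$, the predicted remainder is $T^2$, and the theorem gives $T^{3-\varepsilon}$. The exponent is also larger than $d-2d/n$, the exponent in Schmidt's lower bound \cite{Sch} for the convex discrepancy of arbitrary sets of $T^d$ points.

We prove no matching upper bounds for $D$. Our theorems do not decide the size of the remainder for the Laplace eigenvalues alone, nor the statistics at the scale of the mean spacing.

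Let us describe the method. As in Selberg's argument and in \cite{LS}, the arithmetic input is that traces are integers. The phase $\Phi_m$ is what one expects from the frequency $m$ in a Poisson summation over traces, of the kind considered in \cite{FLN,Alt}. We do not carry out such a summation, and use positivity instead. The new point is the choice of classes. We use those that have $n-1$ eigenvalues of size $T$ and one of size $T^{1-n}$. Their total weight in the trace formula has order $T^N$, which is as large as the Plancherel density at $T$. Yet their traces take only $O(T)$ values, so a test function of frequency $T$ can detect that these values are integers.

In Section \ref{sec:test} we construct such a test function, whose phase is the sum of the $n-1$ largest singular values. In Section \ref{sec:geom} we show that only the above classes contribute, and we estimate their weight. Theorem \ref{intro:corr} is proved in Section \ref{sec:corr}, and the other results are deduced from it in Section \ref{sec:rem}.

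\section{Prolegomena}

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$. The parameter $T$ is large, and a quantity is \emph{negligible} if it is $O_A(T^{-A})$ for every $A$. Implied constants may depend on $\Gamma$, $\mu$, $W$ and other fixed data. They never depend on $T$ or $\varrho$.

Let $\fa=\{H\in\R^n:\sum H_j=0\}$, with the standard inner product and the action of $S_n$. Put $e^H=\diag(e^{H_1},\dots,e^{H_n})$. Let $\fu$ be the space of strictly upper triangular matrices, of dimension $N$, and let $\|\cdot\|$ be the Euclidean norm on $M_n(\R)$.

The coordinates $\sigma_1,\dots,\sigma_r$ identify the spectral chamber $\fa^+$ with
\[
\cP=\{x\in\R^r:x_1>\dots>x_r>0\}.
\]
Until the end of Section \ref{sec:corr} we fix $W$ as in Theorem \ref{intro:corr}. We also view it as a function on $\cP$, with support $\Sigma\subset\cP$.

\subsection{Generalities on the spherical transform}\label{par:sph}
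For $\varphi\in C_c^\infty(K\backslash G/K)$ put
\[
\cA\varphi(H)=\int_\fu\varphi(e^H+Y)\,dY,\qquad
\tilde\varphi(\lambda)=\int_\fa\cA\varphi(H)e^{-i\langle\lambda,H\rangle}\,dH_1\cdots dH_r.
\]
The function $\cA\varphi$ is the Abel transform, and it is $S_n$-invariant. With a suitable Haar measure, convolution by $\varphi$ acts on an eigenfunction of parameter $\lambda\in\fa_{\mathbb C}/S_n$ by the scalar $\tilde\varphi(\lambda)$. The parameters of unitary spherical representations lie in
\[
\cU=\{\lambda\in\fa_{\mathbb C}:\ |\operatorname{Im}\lambda|\le|\rho|,\ \bar\lambda\in S_n\lambda\},
\]
where $\rho$ is half the sum of the positive roots. See \cite{DKV} for these facts. If $\lambda\in\cU$ has regular real part, the permutation sending $\lambda$ to $\bar\lambda$ is trivial, so $\lambda$ is real.

Let $\gamma=\diag(\gamma_1,\dots,\gamma_n)\in G$ have distinct entries, and let $G_\gamma$ be its centraliser. By the Iwasawa decomposition, for a fixed Haar measure on the diagonal group and all $f\in C_c(G)$,
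\begin{equation}\label{eq:orb}
\int_{G_\gamma\backslash G}f(x^{-1}\gamma x)\,dx
=\prod_{i<j}|\gamma_i-\gamma_j|^{-1}\int_K\int_\fu f(k^{-1}(\gamma+Y)k)\,dY\,dk.
\end{equation}

\subsection{Preliminaries on the trace formula}\label{par:tf}
In case (C), define for $f\in C_c^\infty(G)$
\begin{equation}\label{eq:J}
J(f)=\int_{\Gamma\backslash G}\sum_{\gamma\in\Gamma}f(x^{-1}\gamma x)\,dx.
\end{equation}
In case (Z), let $J(f)$ be the value of Arthur's noninvariant trace formula \cite{A78,A81} for $\GL_n$ over $\Q$ at $f\otimes\mathbf 1_{\GL_n(\widehat\Z)}$. We use four properties of $J$.

\smallskip
\noindent\textbf{(J1)} \emph{Continuity.} The number $|J(f)|$ is bounded by a finite sum of $L^1$-norms of left-invariant derivatives of $f$. In case (C) this is the Sobolev inequality. In case (Z) it is the theorem of Finis and Lapid \cite{FL}, which also applies to the distributions $J^L$ of the Levi subgroups $L$.

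\smallskip
\noindent\textbf{(J2)} \emph{Conjugation.} Put $f^y(g)=f(ygy^{-1})$ for $y\in G$. In case (C), $J(f^y)=J(f)$. In case (Z), by \cite[\S3]{A81},
\[
J(f^y)=\sum_Qc_Q\,J^{L_Q}(f_{Q,y}),\qquad
f_{Q,y}(l)=\delta_Q(l)^{1/2}\int_K\int_{U_Q(\R)}f(k^{-1}luk)\,u'_Q(k,y)\,du\,dk.
\]
Here $Q=L_QU_Q$ runs over the finitely many parabolic subgroups containing the diagonal torus, and the $c_Q$ are constants. The weight $u'_Q(k,y)$ is a polynomial in the Iwasawa projection of $ky$, so it is smooth.

\smallskip
\noindent\textbf{(J3)} \emph{Absence of parabolic terms.} If every element of the support of $f$ has $n-1$ eigenvalues of absolute value greater than $1$, then \eqref{eq:J} also holds in case (Z).

Indeed, $J(f)$ is obtained by integrating Arthur's truncated kernel. In that kernel, the term of a proper parabolic subgroup $Q$ involves the test function only at conjugates of elements $\gamma u$, with $\gamma\in L_Q(\Q)$ and $u$ an adelic point of $U_Q$. If such a value is nonzero, the characteristic polynomial of $\gamma$ is reducible, has integer coefficients, and has constant term $\pm1$. Each of its monic factors over $\Q$ has integer coefficients and constant term $\pm1$, and hence has a root of absolute value at most $1$. This contradicts the hypothesis. Only the term of the whole group remains, and it gives \eqref{eq:J}.

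\smallskip
\noindent\textbf{(J4)} \emph{The spectral side.} For $\varphi\in C_c^\infty(K\backslash G/K)$,
\[
J(\varphi)=\sum_{\lambda\in\Lambda}\tilde\varphi(\lambda)+\int\tilde\varphi\,d\nu,
\]
where $\Lambda\subset\cU/S_n$ is the discrete spectrum and $\nu$ is a complex Radon measure on $\cU/S_n$. Moreover,
\begin{equation}\label{eq:spec}
\#\{\lambda\in\Lambda:|\lambda|\le T\}\ll T^d,\qquad
|\nu|\{|\lambda|\le T\}\ll T^N(\log T)^r.
\end{equation}

In case (C) we have $\nu=0$. In case (Z) this is the expansion of \cite{FLM}, estimated as in \cite{Mu,LM}. We recall how the exponent of $\nu$ arises. The measure is a finite sum over proper Levi subgroups $L=\prod_{i=1}^k\GL_{n_i}$ and Weyl elements. Each term is a sum over the unramified spherical discrete spectrum of $L$, together with an integral over at most $k-1$ real variables. By the Weyl upper bound for the factors of $L$, the sum has $O(T^{N_L+n-k})$ terms with parameter $O(T)$, where $N_L=\sum n_i(n_i-1)/2$. On spherical vectors, the integrand is bounded by a finite sum of products of logarithmic derivatives of Rankin--Selberg normalising factors, taken in independent variables. The absolute value of each such derivative has integral $O(T\log T)$ over $[-T,T]$ \cite[\S5]{Mu}. The total is $O(T^{N_L+r}(\log T)^r)$, and $N_L\le N-r$.

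\subsection{Lattice points}\label{par:lattice}
The set $G_T=\{g\in G:\|g\|\le T\}$ has volume $\asymp T^{2N}$. We use two standard facts.

\smallskip
\noindent\textbf{(L1)} Let $\Gamma'$ be a lattice in $\SL_n(\R)$. Let $\Psi\in C_c(M_n(\R))$ be nonnegative, and positive at some matrix of rank $n-1$. Then $T^{-2N}\sum_{\gamma\in\Gamma'}\Psi(\gamma/T)$ has a positive limit \cite{Mau}.

\smallskip
\noindent\textbf{(L2)} There is $\kappa>0$ such that convolution by $\mathbf 1_{G_T}$ has norm $O(T^{2N-\kappa})$ on the orthogonal complement of the constants in $L^2(\Gamma\backslash G/K)$. This is the mean ergodic theorem in the presence of a spectral gap \cite{GN}.

\subsection{Amplitudes}\label{par:amp}
An \emph{amplitude} is a family $(w_T)$ of smooth functions on $\cP$, supported in $\Sigma$, that has an asymptotic expansion $\sum_{k\ge0}T^{-k}w^{(k)}$ in $C^\infty$. Its \emph{leading term} is $w^{(0)}$.

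We use stationary phase with parameters \cite[\S7.7]{Hor}. It will produce operations of the form
\[
w\longmapsto\sum_{k\ge0}T^{-k}L_kw,
\]
where the $L_k$ are differential operators and $L_0$ is multiplication by a nowhere vanishing function. We call such an operation \emph{elliptic}. It is a bijection on amplitudes modulo those that are negligible in $C^\infty$: one solves for the coefficients successively and applies Borel's lemma.

\section{The test functions}\label{sec:test}

\subsection{The phase}
Let $s_1(X)\ge\dots\ge s_n(X)\ge0$ be the singular values of $X\in M_n(\R)$. Put
\[
s(X)=(s_1(X),\dots,s_r(X)),\qquad\psi(X)=s_1(X)+\dots+s_r(X).
\]
These functions are bi-$K$-invariant and homogeneous of degree one. On the open set where $s_1>\dots>s_n$, they are smooth, and so is $s_n^2$. Let $2\epsilon$ be the minimum of $x_r$ on $\Sigma$. Then
\[
Z=\{X:s(X)\in\Sigma,\ s_n(X)\le\epsilon\}
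\]
is a compact subset of that open set. For $Y\in\mathfrak{sl}_n(\R)$, let
\[
\partial_Yf(X)=\frac d{dt}f(e^{tY}Xe^{-tY})\Big|_{t=0}.
\]
These vector fields are tangent to $G$ and commute with dilations.

\begin{lem}\label{lem:crit}
\begin{enumerate}
\item[a)] If $X\in Z$ and $\partial_Y\psi(X)=0$ for all $Y$, then $X$ is symmetric.
\item[b)] Let $x$ be diagonal with nonnegative entries. On $\{Y\in\fu:x+Y\in Z\}$, the only possible critical point of $Y\mapsto\psi(x+Y)$ is $Y=0$. If $x\in Z$, this point is critical and the Hessian there is positive definite.
\end{enumerate}
\end{lem}

\begin{proof}
a) Write $X=\sum_js_ju_jv_j^t$, with orthonormal bases $(u_j)$ and $(v_j)$. For $j\le r$, the derivative of $s_j$ in a direction $E$ is $u_j^tEv_j$. Hence
\[
\partial_Y\psi(X)=\sum_{j\le r}s_j\,(u_j^tYu_j-v_j^tYv_j).
\]
The right side also vanishes for scalar $Y$. So the hypothesis gives $\sum_{j\le r}s_ju_ju_j^t=\sum_{j\le r}s_jv_jv_j^t$. Since $s_1,\dots,s_r$ are distinct and positive, $u_j=\pm v_j$ for $j\le r$, and then also for $j=n$. Thus $X$ is symmetric.

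b) Conjugation by upper triangular matrices preserves $x+\fu$, and conjugation by $K$ preserves $\psi$. The Lie algebras of these two groups span $\mathfrak{gl}_n(\R)$. A critical point $x+Y$ therefore satisfies the hypothesis of a), and so $Y=0$.

Let $x\in Z$. Conjugation by $\diag(\varepsilon_1,\dots,\varepsilon_n)$, with $\varepsilon_i=\pm1$, multiplies $Y_{ij}$ by $\varepsilon_i\varepsilon_j$. These characters are nontrivial and distinct. So the gradient at $0$ vanishes, and the Hessian is diagonal in the coordinates $Y_{ij}$. The singular values of $\left(\begin{smallmatrix}x_i&y\\0&x_j\end{smallmatrix}\right)$ are
\[
\tfrac12\Bigl(\sqrt{(x_i+x_j)^2+y^2}\pm\sqrt{(x_i-x_j)^2+y^2}\Bigr),
\]
and $x_i\ne x_j$. Either their sum or the larger one occurs in $\psi$. Both have positive second derivative at $y=0$.
\end{proof}

\subsection{The transforms}
Fix $m\ge1$. To an amplitude $w$ we attach the function
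\begin{equation}\label{eq:phi}
\varphi(g)=T^{-N/2}\,w_T(s(g)/T)\,e(m\psi(g)),\qquad g\in G.
\end{equation}
It lies in $C_c^\infty(K\backslash G/K)$. On its support, $s_n(g/T)\asymp T^{-n}$. Multiply $w_T(s(X))$ by a smooth function of $s_n(X)^2$ that equals $1$ near $0$ and vanishes beyond $\epsilon^2$. This gives a family $\Psi_T$, bounded in $C^\infty(M_n(\R))$ and supported in $Z$, such that
\[
\varphi(g)=T^{-N/2}\,\Psi_T(g/T)\,e(mT\psi(g/T)).
\]
For $H\in\overline{\fa^+}$ put
\[
x(H)=T^{-1}(e^{H_1},\dots,e^{H_r}),\qquad\theta(H)=e^{H_1}+\dots+e^{H_r}.
\]
Finally, let $V(x)=W(x)(x_1\cdots x_r)^{1/2}$, extended by zero outside $\cP$.

\begin{prop}\label{prop:test}
For each $m\ge1$ there are a function $\varphi_m$ of the form \eqref{eq:phi} and a constant $c_m\ne0$ with the following properties.
\begin{enumerate}
\item[a)] Uniformly for $H\in\overline{\fa^+}$,
\[
\cA\varphi_m(H)=V(x(H))\,e(m\theta(H))+O(T^{-1}).
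\]
\item[b)] For $\lambda\in\fa^+$ and every $A$,
\[
\tilde\varphi_m(\lambda)=c_mT^{-r/2}\,W\Bigl(\frac\lambda{2\pi mT}\Bigr)e^{-i\Phi_m(\lambda)}+O\bigl((T+|\lambda|)^{-A}\bigr).
\]
For $\lambda\in\cU\smallsetminus S_n\fa^+$ we have $\tilde\varphi_m(\lambda)\ll(T+|\lambda|)^{-A}$.
\end{enumerate}
\end{prop}

\begin{proof}
For any amplitude $w$, rescaling $Y$ gives
\[
\cA\varphi(H)=T^{N/2}\int_\fu\Psi_T(x+Y)\,e(mT\psi(x+Y))\,dY,\qquad x=e^H/T.
\]
On the support of the integrand, $x$ and $Y$ are bounded. We apply stationary phase with parameter $x$, using Lemma \ref{lem:crit} b). It produces a factor $T^{-N/2}$. For $H\in\overline{\fa^+}$ the critical value is given by $T\psi(x)=\theta(H)$. The last coordinate is $x_n=T^{-n}/(x_1\cdots x_r)$, and we take Taylor expansions in it. By $S_n$-invariance we obtain
\[
\cA\varphi(H)=\sum_{p\in S_n}F(pH)+E(H),\qquad F(H)=v_T(x(H))\,e(m\theta(H)),
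\]
with $F$ extended by zero outside $\fa^+$. Here $v$ is an amplitude, obtained from $w$ by an elliptic operation. The function $E$ and all its derivatives are negligible, and $E$ is supported where $|H|\ll\log T$. By \S\ref{par:amp}, $v$ can be any prescribed amplitude.

For bounded $\operatorname{Im}\lambda$ and $|H|\ll\log T$, we have $|e^{-i\langle\lambda,H\rangle}|\le T^{O(1)}$. Integration by parts shows that $E$ contributes $O((T+|\lambda|)^{-A})$ to $\tilde\varphi(\lambda)$.

Next, $\langle\lambda,H\rangle=\sum_{j\le r}\sigma_j(\lambda)H_j$. Put $R=2\pi mT$ and $\xi_j=\sigma_j(\lambda)/R$. The Fourier transform of $F$ is
\[
h(\lambda)=T^{-i\sum\sigma_j(\lambda)}\int_\cP v_T(x)\exp\Bigl(iR\sum_{j\le r}(x_j-\xi_j\log x_j)\Bigr)\frac{dx}{x_1\cdots x_r}.
\]
Suppose that $\operatorname{Im}\lambda$ is bounded and that $\operatorname{Re}\xi$ lies outside a fixed neighbourhood of $\Sigma$. Then the gradient of the real phase is $\gg T+|\lambda|$, and integration by parts gives $h(\lambda)\ll(T+|\lambda|)^{-A}$. By \S\ref{par:sph}, this covers every $\lambda\in\cU$ outside $\fa^+$.

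For real $\xi$ near $\Sigma$ there is one critical point, $x=\xi$, with Hessian $\diag(1/\xi_j)$. Hence, up to a negligible error,
\[
h(\lambda)=e^{i\pi r/4}(mT)^{-r/2}\,W_T(\xi)\,e^{-i\Phi_m(\lambda)}.
\]
The amplitude $W_T$ is obtained from $v$ by an elliptic operation whose leading part is multiplication by $(\xi_1\cdots\xi_r)^{-1/2}$. Choose $v$ so that $W_T-W$ is negligible. This gives b). The leading term of $v$ is then $V$, which gives a).
\end{proof}

\section{The geometric side}\label{sec:geom}

We first bound $J$ on derivatives along conjugation. We then use this bound to discard everything except some regular split classes, whose weight is estimated in \S\ref{par:mass}.

\subsection{Behaviour under conjugation}
Let $\|f\|_k$ be the supremum norm of the left-invariant derivatives of $f$ of order at most $k$, taken in a fixed basis.

\begin{lem}\label{lem:conj}
There is an integer $k$, independent of $\ell$, with the following property. Let $\ell\ge0$, $C>0$ and $Y_1,\dots,Y_\ell\in\mathfrak{sl}_n(\R)$. For all smooth $f$ supported in $G_{CT}$,
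\[
|J(\partial_{Y_1}\cdots\partial_{Y_\ell}f)|\ll_{C,Y_1,\dots,Y_\ell}T^k\|f\|_k.
\]
\end{lem}

\begin{proof}
By (J1), the value of $J$ on the left is a derivative of order $\ell$ of $y\mapsto J(f^y)$ at $y=1$. In case (C) this function is constant, and (J1) concludes.

In case (Z) we differentiate the formula in (J2). The derivatives fall only on $u'_Q(k,y)$, and replace it by a bounded function on $K$. If $lu\in G_{CT}$, then $l$, $l^{-1}$ and $u$ have norm at most $T^{O(1)}$. The resulting function of $l$ is therefore supported in a set of polynomial volume. Its derivatives of any fixed order $j$ are $\ll T^{O_j(1)}\|f\|_j$. None of these exponents depends on $\ell$. We conclude by (J1) for $L_Q$.
\end{proof}

\subsection{Reduction to regular split classes}
A symmetric matrix in $Z$ has distinct real eigenvalues, and $n-1$ of them have absolute value at least $2\epsilon$. We can therefore choose $\chi\colon M_n(\R)\to[0,1]$ with the following properties:
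\begin{itemize}
\item $\chi$ is a smooth, compactly supported function of the coefficients of the characteristic polynomial;
\item $\chi=1$ near the symmetric matrices in $Z$;
\item on the support of $\chi$, the eigenvalues are real and distinct, and $n-1$ of them have absolute value greater than $\epsilon$.
\end{itemize}

Let $\gamma\in\Gamma$ satisfy $\chi(\gamma/T)\ne0$. Order its eigenvalues so that $|\gamma_1|\ge\dots\ge|\gamma_n|$; they are all $O(T)$. Put $H_\gamma=(\log|\gamma_j|)_j\in\overline{\fa^+}$ and
\[
a_\gamma=\chi(\gamma/T)\,\vol(\Gamma_\gamma\backslash G_\gamma)\prod_{i<j}|\gamma_i-\gamma_j|^{-1}\ \ge0.
\]
Sums over $\{\gamma\}$ will run over the $\Gamma$-conjugacy classes of these elements.

\begin{prop}\label{prop:geom}
Up to a negligible error,
\[
J(\varphi_m)=\sum_{\{\gamma\}}a_\gamma\,\cA\varphi_m(H_\gamma).
\]
\end{prop}

\begin{proof}
For large $T$, (J3) applies to $g\mapsto\chi(g/T)\varphi_m(g)$. Unfolding \eqref{eq:J} and using \eqref{eq:orb}, we find that its contribution is the stated sum.

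The rest of $\varphi_m$ is $T^{-N/2}(\Theta\,e(t\psi))(g/T)$, where $t=mT$ and $\Theta=(1-\chi)\Psi_T$. The support of $\Theta$ lies in a fixed compact set $Z'\subset Z$ that contains no symmetric matrix. Let $(Y_i)$ be a basis of $\mathfrak{sl}_n(\R)$. By Lemma \ref{lem:crit} a), there are smooth functions $b_i$ with $\sum b_i\,\partial_{Y_i}\psi=1$ near $Z'$. Then
\[
\Theta\,e(t\psi)=\frac1{2\pi it}\sum_i\Bigl(\partial_{Y_i}\bigl(b_i\Theta\,e(t\psi)\bigr)-\partial_{Y_i}(b_i\Theta)\,e(t\psi)\Bigr).
\]
Iterate this identity $\ell$ times. It expresses $\Theta\,e(t\psi)$ as $t^{-\ell}$ times a finite sum of terms
\[
\partial_{Y_{i_1}}\cdots\partial_{Y_{i_j}}\bigl(\Theta'e(t\psi)\bigr),\qquad j\le\ell,
\]
where each $\Theta'$ is supported in $Z'$ and bounded in $C^\infty$. The function $g\mapsto(\Theta'e(t\psi))(g/T)$ has $\|\cdot\|_k$-norm $O(T^k)$. By Lemma \ref{lem:conj}, the total contribution is $O(T^{2k-\ell})$. Since $\ell$ is arbitrary, it is negligible.
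\end{proof}

\subsection{The weight of the classes}\label{par:mass}

\begin{prop}\label{prop:mass}
For large $T$,
\[
\sum_{\{\gamma\}}a_\gamma\ll T^N,\qquad
\sum_{\{\gamma\}:\ \gamma_1,\dots,\gamma_r>0}a_\gamma\,V(x(H_\gamma))\gg T^N.
\]
\end{prop}

\begin{proof}
For nonnegative $\Psi\in C_c(M_n(\R))$ put
\[
I(\Psi)=\int_{\Gamma\backslash G}\sum_{\gamma\in\Gamma}\chi(\gamma/T)\,\Psi(y^{-1}\gamma y/T)\,dy.
\]
Unfolding and \eqref{eq:orb} give
\begin{equation}\label{eq:I}
I(\Psi)=T^N\sum_{\{\gamma\}}a_\gamma\int_K\int_\fu\Psi\bigl(k^{-1}(\diag(\gamma_j/T)+Y)k\bigr)\,dY\,dk.
\end{equation}

\emph{The lower bound.} Choose $b\in\cP$ with $V(b)>0$. Let $\Psi$ be positive at $\diag(b_1,\dots,b_r,0)$ and supported in a small neighbourhood of that matrix, on which $\chi=1$. Apply (L1) to the lattices $y^{-1}\Gamma y\cap\SL_n(\R)$. Fatou's lemma then gives $I(\Psi)\gg T^{2N}$. The inner integrals in \eqref{eq:I} are bounded. If the neighbourhood is small enough, they vanish unless $\gamma_1,\dots,\gamma_r>0$ and $V(x(H_\gamma))\ge V(b)/2$. This proves the second estimate.

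\emph{The upper bound.} Let $\Psi=1$ on a large ball, so that all the inner integrals in \eqref{eq:I} are $\gg1$. It suffices to show that $I(\Psi)\ll T^{2N}$. The integrand of $I(\Psi)$ is bounded by a constant times
\[
n_T(y)=\#\{\gamma\in\Gamma:y^{-1}\gamma y\in G_{CT}\}
\]
for some $C$. In case (C), a packing argument gives $n_T(y)\ll T^{2N}$ uniformly in $y$, and we are done.

In case (Z) we integrate over a Siegel set. Write $y=uak$, with $u$ in a compact set of upper unipotent matrices, $a=\diag(a_1,\dots,a_n)$ and $a_i/a_{i+1}\gg1$. The measure is $\delta(a)^{-1}du\,da\,dk$, where $\delta(a)=\prod_{i<j}a_i/a_j$. The element $a^{-1}y$ stays in a compact set.

If $\chi(\gamma/T)\ne0$, the characteristic polynomial of $\gamma$ is irreducible, by the argument in (J3). So for each $i<n$ there is a nonzero entry $\gamma_{jl}$ with $j>i\ge l$. The corresponding entry of $a^{-1}\gamma a$ has absolute value at least $a_l/a_j\gg a_i/a_{i+1}$. Thus the integrand vanishes unless
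\begin{equation}\label{eq:range}
a_i/a_{i+1}\ll T\qquad(1\le i<n).
\end{equation}

Let $p\in C_c(K\backslash G/K)$ be nonnegative with integral $1$, and put $P_y(z)=\sum_\gamma p(y^{-1}\gamma z)$. This function has integral $1$ on $\Gamma\backslash G$. Its squared $L^2$-norm is at most a constant times the number of $\gamma$ for which $a^{-1}\gamma a$ lies in a fixed compact set. Counting entry by entry, this number is $O(\delta(a))$.

Let $F=\mathbf 1_{G_{C'T}}$, and let $\mathcal R(F)$ be the corresponding convolution operator. For $C'$ large enough,
\[
n_T(y)\le\sum_\gamma\iint p(z)p(z')F(z^{-1}y^{-1}\gamma yz')\,dz\,dz'=\langle \mathcal R(F)P_y,P_y\rangle.
\]
By (L2), the right side is $\ll T^{2N}+T^{2N-\kappa}\delta(a)$. Integrating over the range \eqref{eq:range} gives
\[
I(\Psi)\ll T^{2N}+T^{2N-\kappa}(\log T)^r\ll T^{2N}.\qedhere
\]
\end{proof}

\section{Correlation of the spectrum with the phase}\label{sec:corr}

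\begin{theo}\label{thm:corr}
There is an integer $M$ such that, for all large $T$,
\[
\max_{1\le m\le M}\ \Bigl|\sum_{\lambda\in\Lambda^+}W\Bigl(\frac{\lambda}{2\pi mT}\Bigr)e^{i\Phi_m(\lambda)}\Bigr|\asymp T^{N+r/2}=T^{d-r/2}.
\]
\end{theo}

\begin{proof}
For $m\in\Z$ put
\[
S_m=\sum_{\{\gamma\}}a_\gamma\,V(x(H_\gamma))\,e(m\theta(H_\gamma)).
\]
By Proposition \ref{prop:mass}, $|S_m|\le S_0\le C_1T^N$. For fixed $m\ge1$, Propositions \ref{prop:test} a), \ref{prop:geom} and \ref{prop:mass} give
\[
J(\varphi_m)=S_m+O(T^{N-1}).
\]
On the spectral side, (J4) and Proposition \ref{prop:test} b) give
\[
J(\varphi_m)=c_mT^{-r/2}\sum_{\lambda\in\Lambda^+}W\Bigl(\frac\lambda{2\pi mT}\Bigr)e^{-i\Phi_m(\lambda)}+O\bigl(T^{N-r/2}(\log T)^r\bigr).
\]
Both errors are $o(T^N)$, and the last sum is the complex conjugate of the sum in the theorem. The upper bound follows. For the lower bound, it remains to find $M$, independent of $T$, such that $\max_{1\le m\le M}|S_m|\gg T^N$.

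Suppose that $\gamma_1,\dots,\gamma_r>0$ and $V(x(H_\gamma))\ne0$. Then $|\gamma_n|\asymp T^{-r}$, and the integrality of the trace gives
\begin{equation}\label{eq:integer}
\theta(H_\gamma)=\tr\gamma-\gamma_n\in\Z+O(T^{-r}).
\end{equation}
We have no such information for the other signs, and we treat them by positivity. The Fej\'er kernel
\[
F_M(\theta)=\sum_{|m|<M}\Bigl(1-\frac{|m|}M\Bigr)e(m\theta)
\]
is nonnegative and equals $M$ on $\Z$. By \eqref{eq:integer} and Proposition \ref{prop:mass}, there is $C_2>0$, independent of $M$, such that
\[
\sum_{|m|<M}\Bigl(1-\frac{|m|}M\Bigr)S_m
=\sum_{\{\gamma\}}a_\gamma V(x(H_\gamma))F_M(\theta(H_\gamma))\ge C_2MT^N
\]
once $T$ is large in terms of $M$. Fix $M>2C_1/C_2$. The term $m=0$ is at most half of the right side. Since $S_{-m}=\overline{S_m}$, some $m$ with $1\le m<M$ satisfies $|S_m|\ge C_2T^N/4$.
\end{proof}

\section{The remainder in Weyl's law}\label{sec:rem}

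We first restate Theorem \ref{thm:corr} in terms of $D$. We then write the oscillating function as a superposition of indicator functions, of balls in \S\ref{par:balls} and of convex bodies in \S\ref{par:convex}.

\subsection{Removing the main term}
Put $\ell(\tau)=\sum_{j\le r}\sigma_j(\tau)$ and $R=2\pi mT$. Then
\begin{equation}\label{eq:scale}
\Phi_m(R\tau)=R\,(\log T)\,\ell(\tau)+R\sum_{j\le r}\sigma_j(\tau)(\log\sigma_j(\tau)-1).
\end{equation}

\begin{lem}\label{lem:D}
Let $W\in C_c^\infty(\fa^+)$ be nonnegative and nonzero. There is $M$ such that, for each large $T$ and some $m\le M$, the function $f(\tau)=W(\tau/R)e^{i\Phi_m(\tau)}$ satisfies
\[
\Bigl|\int f\,dD\Bigr|\gg T^{N+r/2}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:scale}, $\Phi_m(R\tau)/(R\log T)$ tends to $\ell(\tau)$ in $C^\infty$ near the support of $W$. The linear form $\ell$ has no critical point. Since $\mu$ is admissible, integration by parts shows that $\int f\,d\mu$ is negligible. Now apply Theorem \ref{thm:corr}.
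\end{proof}

By \eqref{eq:spec}, the total variation of $D$ on $T\cK$ is $O(T^d)$ for each compact $\cK\subset\fa^+$.

\subsection{Balls}\label{par:balls}
We average over the radius to avoid the zeros of the Fourier transform of a ball. This device comes from the work of Beck and Montgomery on irregularities of distribution \cite{Beck,Mon}.

\begin{theo}\label{thm:var}
Let $\cC$ be as in \S\ref{par:results}. There are $c,\eta>0$ such that, for all large $T$ and all $0<\varrho\le\eta T$,
\[
\mathcal V:=\int_1^2\int_{\cC(cT,T)}|D(B(\tau,s\varrho))|^2\,d\tau\,ds\gg T^{2N}\varrho^{2r}(1+\varrho\log T)^{-n}.
\]
\end{theo}

\begin{proof}
Take $W$ supported in $\cC(\frac12,1)$, and apply Lemma \ref{lem:D} with $T/(2\pi M)$ in place of $T$. We obtain a function $f$ with $R\in[T/M,T]$. Put $c=1/(2M)$. Choose $\eta$ so small that the $3\eta T$-neighbourhood of the support of $f$ lies in $\cC(cT,T)$, and the $2\eta T$-neighbourhood of $\cC(cT,T)$ lies in $T\cK$ for a fixed compact $\cK\subset\fa^+$.

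We have $\|f\|_{L^2}^2\ll T^r$. On the support of $f$, the gradient of $\Phi_m$ is $H_T+O(1)$, where $H_T=(\log T)(1,\dots,1,-r)$. By integration by parts, there is $C$ such that the Fourier transform of $f$ satisfies
\begin{equation}\label{eq:fhat}
\hat f(H)\ll_A(T|H-H_T|)^{-A}\qquad(|H-H_T|\ge C).
\end{equation}

Let $k_s$ be the indicator function of $B(0,s\varrho)$. Fix a nonzero $\zeta\in C_c^\infty((1,2))$ with $0\le\zeta\le1$, and put
\[
q(H)=\int\zeta(s)\,\hat k_s(H)^2\,ds=\varrho^{2r}q_1(\varrho H),
\]
where $q_1$ does not depend on $\varrho$. The Fourier transform of the unit ball is real, radial and analytic, and it is positive at $0$. Hence $q_1>0$ everywhere. For large $|H|$, that transform equals $\operatorname{Re}(b(|H|)e^{i|H|})$, where $b$ is a symbol of order $-n/2$ with $|b(t)|\asymp t^{-n/2}$. After squaring and integrating in $s$, the oscillating terms decay rapidly, with all their derivatives. Therefore
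\[
q_1(H)\asymp(1+|H|)^{-n},\qquad\partial^\alpha q_1(H)\ll(1+|H|)^{-n-|\alpha|}.
\]
Put $Q=\varrho^{2r}(1+\varrho\log T)^{-n}$. On the set $|H-H_T|\le2C$ we then have $q\asymp Q$, and $Q/q$ is bounded in $C^\infty$, uniformly in $T$ and $\varrho$.

Let $\chi_1$ be smooth, equal to $1$ for $|H|\le C$, and supported in $|H|\le2C$. Define $f_1$ by
\[
\hat f_1(H)=\chi_1(H-H_T)\,\frac Q{q(H)}\,\hat f(H).
\]
Thus $f_1$ is the convolution of $f$ with a function that decays rapidly, uniformly in $T$ and $\varrho$. Let $f_2$ be the restriction of $f_1$ to the $\eta T$-neighbourhood of the support of $f$, extended by zero. Then $f_1-f_2$ is negligible in $L^\infty$ and in $L^2$. Note also that $\varrho^{2r}\le T^{O(1)}Q$. By \eqref{eq:fhat} and Fourier inversion,
\begin{equation}\label{eq:super}
\int\zeta(s)\,k_s*k_s*f_2\,ds=Qf+O(QT^{-A})
\end{equation}
uniformly on $\fa$. By Plancherel's theorem,
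\begin{equation}\label{eq:planch}
\int\zeta(s)\,\|k_s*f_2\|_{L^2}^2\,ds\ll\int q\,|\hat f_1|^2+QT^{-A}\ll QT^r.
\end{equation}

Integrate \eqref{eq:super} against $D$ on $T\cK$. This gives
\[
QT^{N+r/2}\ll\Bigl|\int\zeta(s)\int D(B(\tau,s\varrho))\,(k_s*f_2)(\tau)\,d\tau\,ds\Bigr|.
\]
The function $k_s*f_2$ vanishes outside $\cC(cT,T)$. By the Cauchy--Schwarz inequality and \eqref{eq:planch}, the right side is $\ll\mathcal V^{1/2}(QT^r)^{1/2}$. Hence $\mathcal V\gg QT^{2N}$.
\end{proof}

\begin{cor}\label{cor:ball}
For every large $T$, some ball $B\subset\fa^+$ with centre in $\cC(cT,T)$ and radius in $[\eta T,2\eta T]$ satisfies
\[
|D(B)|\gg T^{N-1/2}(\log T)^{-n/2}.
\]
\end{cor}

\begin{proof}
Take $\varrho=\eta T$. The mean of $|D(B)|^2$ is then $\gg T^{2N+r-n}(\log T)^{-n}$, and $r-n=-1$.
\end{proof}

\subsection{Convex bodies}\label{par:convex}
A convex body is a compact convex set with nonempty interior. With the Hausdorff metric, the convex bodies in $\fa^+$ form a locally compact space, and hence a Baire space.

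\begin{theo}\label{thm:convex}
Let $\omega$ be a positive function tending to $0$ at infinity. For a residual set of convex bodies $\Omega\subset\fa^+$, there are arbitrarily large $R$ with
\begin{equation}\label{eq:convex}
|D(R\Omega)|>\omega(R)\,\frac{R^{d-1-r/2}}{\log R}.
\end{equation}
\end{theo}

\begin{proof}
Let $\mathcal G_j$ be the set of $\Omega$ for which there is $R\ge j$ such that \eqref{eq:convex} holds and the boundary of $R\Omega$ misses $\Lambda^+$. This set is open. By Baire's theorem, it suffices to prove that it is dense.

Let $P\subset\fa^+$ be a simple polytope on which $\ell$ attains its maximum at a single vertex $v_0$. Such polytopes are dense. Choose linear coordinates $y_1,\dots,y_r$ in which the facets through $v_0$ correspond to the inequalities $y_i\le y_i(v_0)$. Let $P_v$ be obtained by replacing these with $y_i\le y_i(v)$ and keeping the other inequalities.

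Let $\cO$ be a small coordinate box around $v_0$, on which those other inequalities hold strictly. For $v\in\cO$, the polytope $P_v$ is close to $P$. Choose a nonnegative, nonzero $W\in C_c^\infty(\cO)$, and put $W^*=(-1)^r\partial_{y_1}\cdots\partial_{y_r}W$. Then, for every $\tau$,
\begin{equation}\label{eq:W}
W(\tau)=\int_\cO W^*(v)\,\mathbf 1_{P_v}(\tau)\,dy(v).
\end{equation}

Let $T$ be large, and take $m$, $R$ and $f$ from Lemma \ref{lem:D}. Let $[t_0,t_1]$ be the range of $\Phi_m$ on $R\overline\cO$. Its length is $O(R\log R)$. On $R\cO$ we have
\[
e^{i\Phi_m}=e^{it_1}\mathbf 1_{\Phi_m\le t_1}-i\int_{t_0}^{t_1}e^{it}\,\mathbf 1_{\Phi_m\le t}\,dt.
\]
Together with \eqref{eq:W}, this writes $f$ as a superposition, of total mass $O(R\log R)$, of the indicator functions of the sets $R\Omega_{v,t}$, where
\[
\Omega_{v,t}=\{\tau\in P_v:\Phi_m(R\tau)\le t\},\qquad v\in\cO,\ t\in[t_0,t_1].
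\]
By Lemma \ref{lem:D}, one of these sets satisfies
\[
|D(R\Omega_{v,t})|\gg\frac{R^{N+r/2-1}}{\log R}=\frac{R^{d-1-r/2}}{\log R}.
\]
The implied constant does not depend on $T$. Since $\omega\to0$, inequality \eqref{eq:convex} holds for this set when $T$ is large.

The function $\Phi_m$ is convex, so $\Omega_{v,t}$ is convex. By \eqref{eq:scale},
\[
P_v\cap\Bigl\{\ell\le\min_{\overline\cO}\ell-\frac C{\log T}\Bigr\}\ \subset\ \Omega_{v,t}\ \subset\ P_v
\]
for a constant $C$. As $v_0$ is the only maximum of $\ell$ on $P$, the set $\Omega_{v,t}$ is a convex body arbitrarily close to $P$, provided that $\cO$ is small and $T$ is large.

Finally, replace $\Omega_{v,t}$ by a sufficiently small closed parallel neighbourhood. Since $\Lambda^+$ is locally finite, the dilate by $R$ gains no point of $\Lambda^+$ and has none on its boundary. Its $\mu$-measure changes by an arbitrarily small amount. We obtain an element of $\mathcal G_j$ as close to $P$ as we wish.
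\end{proof}

\begin{thebibliography}{99}

\bibitem{Alt} S. A. Altu\u g, \emph{Beyond endoscopy via the trace formula: 1. Poisson summation and isolation of special representations}, Compos. Math. 151 (2015).

\bibitem{A78} J. Arthur, \emph{A trace formula for reductive groups I: terms associated to classes in $G(\Q)$}, Duke Math. J. 45 (1978).

\bibitem{A81} J. Arthur, \emph{The trace formula in invariant form}, Ann. of Math. 114 (1981).

\bibitem{Beck} J. Beck, \emph{Irregularities of distribution. I}, Acta Math. 159 (1987).

\bibitem{BGGS} E. Bogomolny, B. Georgeot, M.-J. Giannoni and C. Schmit, \emph{Chaotic billiards generated by arithmetic groups}, Phys. Rev. Lett. 69 (1992).

\bibitem{BSS} J. Bolte, G. Steil and F. Steiner, \emph{Arithmetical chaos and violation of universality in energy level statistics}, Phys. Rev. Lett. 69 (1992).

\bibitem{DKV} J. J. Duistermaat, J. A. C. Kolk and V. S. Varadarajan, \emph{Spectra of compact locally symmetric manifolds of negative curvature}, Invent. Math. 52 (1979).

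\bibitem{FL} T. Finis and E. Lapid, \emph{On the continuity of the geometric side of the trace formula}, Acta Math. Vietnam. 41 (2016).

\bibitem{FLM} T. Finis, E. Lapid and W. M\"uller, \emph{On the spectral side of Arthur's trace formula: absolute convergence}, Ann. of Math. 174 (2011).

\bibitem{FLN} E. Frenkel, R. Langlands and B. C. Ng\^o, \emph{Formule des traces et fonctorialit\'e: le d\'ebut d'un programme}, Ann. Sci. Math. Qu\'ebec 34 (2010).

\bibitem{GN} A. Gorodnik and A. Nevo, \emph{The ergodic theory of lattice subgroups}, Ann. of Math. Studies 172, Princeton, 2010.

\bibitem{Hej} D. Hejhal, \emph{The Selberg trace formula for $\mathrm{PSL}(2,\R)$, Vol. 1}, Lecture Notes in Math. 548, Springer, 1976.

\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{Klee} V. Klee, \emph{Some new results on smoothness and rotundity in normed linear spaces}, Math. Ann. 139 (1959).

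\bibitem{LM} E. Lapid and W. M\"uller, \emph{Spectral asymptotics for arithmetic quotients of $\SL(n,\R)/\mathrm{SO}(n)$}, Duke Math. J. 149 (2009).

\bibitem{LS} W. Luo and P. Sarnak, \emph{Number variance for arithmetic hyperbolic surfaces}, Comm. Math. Phys. 161 (1994).

\bibitem{MT} J. Matz and N. Templier, \emph{Sato--Tate equidistribution for families of Hecke--Maass forms on $\SL(n,\R)/\mathrm{SO}(n)$}, Algebra Number Theory 15 (2021).

\bibitem{Mau} F. Maucourant, \emph{Homogeneous asymptotic limits of Haar measures of semisimple linear groups and their lattices}, Duke Math. J. 136 (2007).

\bibitem{Mon} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS 84, Amer. Math. Soc., 1994.

\bibitem{Mu} W. M\"uller, \emph{Weyl's law for the cuspidal spectrum of $\SL_n$}, Ann. of Math. 165 (2007).

\bibitem{Sar} P. Sarnak, \emph{Arithmetic quantum chaos}, in The Schur lectures (1992), Israel Math. Conf. Proc. 8, 1995.

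\bibitem{Sch} W. M. Schmidt, \emph{Irregularities of distribution. IX}, Acta Arith. 27 (1975).

\end{thebibliography}

\end{document}
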